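# s-IDENTITIES IN PRIME JORDAN ALGEBRAS AND SUPERALGEBRAS

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

Denote by $J[X]$ the free unital Jordan algebra on a countable set $X$, and by $S$ the kernel of its natural map onto the free special algebra $SJ[X]$. The elements of $S$ are the *s-identities*. An algebra satisfying all of them is *i-special*. Glennie [3] found an s-identity of degree 8 that fails in the Albert algebra $\mathbb A$, and Sverchkov [4] derived from it all s-identities in three variables.

The algebras that violate s-identities were studied by Zelmanov [5], who proved that a prime *nondegenerate* Jordan algebra is special or is an Albert ring, that is, a central order in a form of $\mathbb A$. Prime degenerate algebras exist [6–8] and are not covered by this theorem. Among superalgebras, the Kac superalgebra $K_{10}$ is not i-special [7]. Cantarini and Kac [9] classified the simple linearly compact Jordan superalgebras. Shestakov and Zelmanov [10] stated the conjecture that $K_{10}$ is the only simple Jordan superalgebra with nonzero odd part that is not i-special. They settled it for unital superalgebras outside a certain proper subvariety, and treated unital primitive superalgebras of finite multiplicative length.

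We prove that **every prime Jordan algebra, degenerate or not, is i-special or is an Albert ring** (Theorem 5). We also prove that **every prime Jordan superalgebra is i-special or has the same identities as $\mathbb A$ or $K_{10}$**, and that a simple one which is not i-special is a form of $\mathbb A$ or $K_{10}$ (Theorem 4). No unit or finiteness condition is assumed, so this proves the conjecture above. Both results come from the following fact: **an s-identity that holds in $\mathbb A$ and in $K_{10}$ generates a solvable T-ideal** (Theorem 3). For alternative algebras, results of this kind are due to Zelmanov and Shestakov [11].

Several ideas are borrowed. Counting eigenvalues against the degree of an s-identity (Sec. 2) is related to arguments in [5, 10]. The passage from a large Young diagram to one even or odd variable (Sec. 3) comes from Zelmanov's work on Engel algebras [12]; Snowden [13] proved a commutative analog of Theorem 1. The use of algebraic independence of forms of infinite rank (Sec. 5) is suggested by [14].

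The ground field $F$ has characteristic 0. *Prime* means that $\{I,I',I\}\ne0$ for all nonzero ideals $I,I'$. Basic facts on Jordan algebras can be found in [1, 2].

## 1. AUXILIARY RESULTS

We put $\{x,y,z\}=(xy)z+(zy)x-(xz)y$, $U_xy=\{x,y,x\}$, and $R_xy=xy$. Varieties consist of unital algebras, and T-ideals admit the substitution of $1$. We write $T(q)$ for the T-ideal generated by $q$ and $\mathrm{Id}(B)$ for the ideal of identities of $B$. If $Q$ is a T-ideal, then $Q(J)$ is the span of the values of its multilinear elements on $J$. An algebra or variety is *PI* if it satisfies an identity not belonging to $S$.

Let $\Lambda$ be a free supercommutative algebra with countably many even and odd generators. For a superspace $V$, put $V(\Lambda)=(\Lambda\otimes V)_0$. The identities of a superalgebra $J$ are those of the ordinary algebra $J(\Lambda)$. Formulas are written for elements of $V(\Lambda)$; for homogeneous elements of $V$ they are read with the sign rule. Subspaces, ideals, and dual spaces are graded.

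The *Kantor double* of a Poisson superalgebra $P$ has as its $\Lambda$-points the pairs $(a,\xi)$, with $a$ even and $\xi$ odd in $\Lambda\otimes P$. Its product is
$$(a,\xi)(b,\eta)=(ab+\{\xi,\eta\},\ a\eta+b\xi).\tag{1}$$

We use the standard identities
$$R_{(bc)a}=R_{ab}R_c+R_{ac}R_b+R_{bc}R_a-R_bR_aR_c-R_cR_aR_b,\tag{2}$$
$$((ab)c)d+((ad)c)b+((bd)c)a=(ab)(cd)+(ad)(cb)+(bd)(ca),\tag{3}$$
$$a\{x,y,z\}=\{ax,y,z\}-\{x,ay,z\}+\{x,y,az\},\tag{4}$$
$$\{U_ya,c,b\}+\{U_yc,a,b\}=2\{y,\{a,y,c\},b\},\tag{5}$$
and the following known results.

**(A)** [5, 15] The McCrimmon radical of a Jordan algebra is nil, and is the intersection of the ideals with prime nondegenerate quotient. A prime nondegenerate algebra is special or is an Albert ring. If it is PI, then it is a central order in a simple algebra which is either finite-dimensional over its center or the algebra $J(V)$ of a bilinear form.

**(B)** The multiplication algebra of a finitely generated Jordan PI-algebra is PI [16]. A finitely generated associative PI-algebra has nilpotent Jacobson radical [17] and finite-dimensional simple modules.

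**(C)** [18] A Jordan nil algebra of bounded index is solvable.

**(D)** [9] Over an algebraically closed field $K$, a linearly compact Jordan superalgebra with nonzero product and no nontrivial closed ideals is one of the following:

* a unital special superalgebra of matrix or superform type;
* one of the unital superalgebras $JP(m,n)$, $JCK$, $D_t$, $\mathbb A$, $K_{10}$;
* one of the nonunital superalgebras $K_3$, $JS$.

The even parts of $K_3$ and $JS$ are $K$ and $K[[t]]$, and their unit acts on the odd part as $1/2$. The odd part of $K_3$ is a plane on which the product is a nonzero skew form. The odd part of $JS$ is a free $K[[t]]$-module of rank 1.

**(E)** [19] Kantor doubles, including (1) and $JP(m,n)$, are i-special, and $JCK$ is special.

**(F)** [20] Jordan coalgebras are locally finite-dimensional. Equivalently, a linearly compact Jordan algebra is an inverse limit of finite-dimensional ones.

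**(G)** [21] If $B_1,\dots,B_m$ are linear maps and $B_1x,\dots,B_mx$ are linearly dependent for every $x$, then some nontrivial combination of the $B_i$ has finite rank.

**LEMMA 1.** *If a subspace $W$ of a unital Jordan algebra $J$ is stable under inner derivations, then $(WJ)J$ is the ideal generated by $W$. In particular, $T(q)$ is spanned by the values of $(qu)v$.*

**Proof.** By (2), $R_bR_aR_c+R_cR_aR_b$ is a sum of shorter products. The difference $R_bR_aR_c-R_cR_aR_b$ is a sum of products of an inner derivation and one operator $R$. Also $[D,R_a]=R_{Da}$ for a derivation $D$. By induction on length, the multiplication algebra is spanned by operators that apply several inner derivations and then at most two multiplications. □

**LEMMA 2.** *For a PI-variety $\mathcal V$ and integers $n,r$, there is $m$ with the following property. Suppose $J\in\mathcal V$, $z\in J$, and $(U_tz)^n=0$ for all $t\in J$. Then every monomial in $z$ and $r$ further elements of $J$ vanishes if its degree in $z$ is at least $m$.*

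**Proof.** It suffices to consider the algebra $E\in\mathcal V$ with generators $z,x_1,\dots,x_r$ and relations $(U_tz)^n=0$, $t\in E$. By (2), its multiplication algebra $\mathcal U$ is generated by the $R_a$, where $a$ is a generator or a product of two generators. By (B), $\mathcal U$ is PI.

Let $M$ be a simple $\mathcal U$-module; it is finite-dimensional. If $R_a=0$ on $M$, then (2) shows that the elements $b$ with $R_{ab}=0$ on $M$ form a subalgebra. Hence
$$N=\{a\in E\mid R_{ab}=0\text{ on }M\text{ for all }b\in E\}$$
has finite codimension. It is an ideal, again by (2). Thus $M$ is an irreducible bimodule over the finite-dimensional algebra $E/N$, and the radical of $E/N$ annihilates it [2].

The image of $z$ lies in this radical. Indeed, in the semisimple quotient we have $\operatorname{tr}(t^2z)=\operatorname{tr}(U_tz)=0$ for all $t$, and the trace form is nondegenerate.

Therefore all $R_{zx}$, $x\in E$, lie in the Jacobson radical of $\mathcal U$, which is nilpotent. By (2), a monomial of degree at least $m$ in $z$ is a combination of elements obtained from $1$ by the generating operators, at least $m/2$ of which involve $z$. It vanishes for large $m$. □

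## 2. REDUCTION TO PI-ALGEBRAS

**LEMMA 3.** *Let $g(z,y_1,\dots,y_m)$ be a multilinear s-identity. Suppose that elements $c,y_1,\dots,y_m$ of a unital Jordan algebra $J$ satisfy $\{y_i,c,J\}=\{c,y_i,J\}=0$. Then $g(\{a,c,b\},y_1,\dots,y_m)=0$ for all $a,b\in J$.*

**Proof.** Put $Y=\{y\mid \{y,c,J\}=\{c,y,J\}=0\}$ and $N=\{a\mid\{a,c,J\}=0\}$. By (5), $U_yJ\subseteq N$ for $y\in Y$. In particular, $y^2\in N$, so $y^2c=0$. The equality $\{u,c,v\}+\{c,u,v\}=2(uc)v$ now gives $y^2\in Y$. Thus $Y$ is a subalgebra.

Since $Yc=0$, identity (4) gives
$$y\{a,c,b\}=\{ya,c,b\}+\{a,c,yb\},\qquad y\in Y.$$
Hence $YN\subseteq N$. On $M=J/N$ we have $U_y=0$, so $y\mapsto 2R_y$ is a special representation of $Y$ on $M$. The displayed equality says that $\{J,c,J\}$ is a quotient of the $Y$-bimodule $M\otimes M$.

This bimodule comes from an associative bimodule, with the left action on the first factor and the right action on the second. Therefore the operator $z\mapsto g(z,y_1,\dots,y_m)$ annihilates it. □

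**PROPOSITION 1.** *For every multilinear s-identity $q$, there is $f\notin S$ such that $T(q)\,T(f)=0$ in $J[X]$.*

**Proof.** Given a multilinear s-identity $g(z,y_1,\dots,y_m)$, we construct $f\notin S$ with $g(f,y_1,\dots,y_m)=0$. By Lemma 1, the case $g=((qu)v)((zu')v')$ gives the proposition.

Put $r=2m$ and take new variables $x,a_0,\dots,a_r,b_0,\dots,b_r$. Write $\sigma u=2xu$ and $\rho u=U_xu$; these operators commute. By Macdonald's theorem,
$$\begin{aligned}\{u,x^{n+2},v\}-\{\sigma u,x^{n+1},v\}+\{\rho u,x^n,v\}&=0,\\ \{x^{n+2},u,v\}-\{x^{n+1},\sigma u,v\}+\{x^n,\rho u,v\}&=0.\end{aligned}\tag{6}$$

Consider the polynomial ring in commuting variables $t_j,\lambda_j,\mu_j$ $(0\le j\le r)$ and $\sigma_k,\rho_k$ $(1\le k\le m)$. Define a linear map $\Omega$ from it to $J[X]$ by sending $\prod_j t_j^{n_j}\lambda_j^{p_j}\mu_j^{q_j}\prod_k\sigma_k^{c_k}\rho_k^{d_k}$ to
$$g(z_0z_1\cdots z_r,\ \sigma^{c_1}\rho^{d_1}y_1,\dots,\sigma^{c_m}\rho^{d_m}y_m),\qquad z_j=\{\sigma^{p_j}a_j,\ x^{n_j},\ \sigma^{q_j}b_j\}.$$
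The product of the $z_j$ is left-normed. Put $\alpha_j=\lambda_j-t_j$ and $\beta_j=\mu_j-t_j$. By Macdonald's theorem, multiplication by $\alpha_j+\beta_j$ replaces $z_j$ with $\sigma z_j$, and multiplication by $\alpha_j\beta_j$ replaces it with $\rho z_j$. Set
$$p(t)=\prod_{k=1}^m(t^2-\sigma_kt+\rho_k),\qquad P_i=p(t_i)\prod_{j\ne i}(t_i-\alpha_j)(t_i-\beta_j).$$

We claim that $\Omega$ kills the ideal generated by $P_i$. Regard $g(z_0\cdots z_r,y_1,\dots,y_m)$ as a multilinear s-identity in independent variables, and put $z_i=\{a,c,b\}$. By Lemma 3, the result belongs to the ideal generated by all $\{w,c,u\}$ and $\{c,w,u\}$, where $w$ is one of the $y_k$ or $z_j$, $j\ne i$. So it is a sum of multilinear terms, each containing such a triple product. In each term, the quadratic factor of $P_i$ corresponding to $w$ produces zero by (6). This proves the claim.

Since $p$ is monic of degree $r$, the Vandermonde determinant $\Delta(t_0,\dots,t_r)$ lies in the ideal generated by the $p(t_i)$. Hence $\Omega$ kills
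$$D=\Delta(t_0,\dots,t_r)\prod_{i\ne j}(t_i-\alpha_j)(t_i-\beta_j).$$
The polynomial $D$ does not involve $\sigma_k,\rho_k$, so $\Omega(D)=g(f,y_1,\dots,y_m)$ for a polynomial $f$ in $x,a_j,b_j$.

Expand $f$ in the free associative algebra, and consider the words $x^*a_0x^*b_0x^*a_1\cdots b_rx^*$. Their coefficients are, up to a nonzero factor, those of $D$ after the identification $\beta_j=\alpha_{j+1}$. Here $\alpha_j,t_j,\beta_j$ record the powers of $x$ before $a_j$, after $a_j$, and after $b_j$. The resulting polynomial is nonzero, so $f\notin S$. □

## 3. REDUCTION TO SUPERALGEBRAS

**THEOREM 1.** *Let $\mathcal V$ be a PI-variety, $\mathcal F$ its free superalgebra with countably many even and odd generators, and $Q=T(q)$ with $q$ multilinear. If every even element of $Q(\mathcal F)$ is nilpotent, then $Q$ is solvable modulo the identities of $\mathcal V$.*

**Proof.** By Lemma 1, we may assume that $Q$ is spanned by the values of $q=q(x_1,\dots,x_d)$. Call a subspace $W\subseteq\mathcal F$ *small* if there is $n$ such that
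$$(U_tz)^n=0\quad\text{for all }z\in W(\Lambda),\ t\in\mathcal F(\Lambda).$$
For distinct homogeneous free generators $x_1,\dots,x_j$, let $W(x_1,\dots,x_j)$ be the span of $q(x_1,\dots,x_j,\mathcal F,\dots,\mathcal F)$. We show by descending induction on $j$ that these spaces are small, for every choice of parities. For $j=0$ and $t=1$, this says that $Q$ is nil of bounded index, and (C) applies.

Let $j=d$ and $u=q(x_1,\dots,x_d)$. If $u$ is odd, then $z=\gamma u$ with $\gamma\in\Lambda_1$, so $(U_tz)^2=0$. If $u$ is even, then $U_tu$ is nilpotent for a new even free generator $t$. This generator can be replaced by any element of $\mathcal F(\Lambda)$, so $Fu$ is small.

Now suppose that $W'=W(x_1,\dots,x_j,x)$ is small for both parities of $x$. Choose $m$ by Lemma 2, with $r=2$, for both cases. Take $N>(m-1)^2$, and let $H(z_1,\dots,z_N;t)$ be the complete linearization in $z$ of $(U_tz)^N$.

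For $z\in W'(\Lambda)$ and $z',t\in\mathcal F(\Lambda)$, the component of $(U_t(z+z'))^N$ of degree $m$ in $z$ is zero. Hence $H$ vanishes whenever $m$ of its arguments $z_i$ belong to $W'$. Put
$$G(v_1,\dots,v_N)=H\bigl(q(x_1,\dots,x_j,v_1,Y_1),\dots,q(x_1,\dots,x_j,v_N,Y_N);t\bigr),$$
where $t$, the $v_i$, and the entries of the tuples $Y_i$ are new even free generators.

Choose any $m$ of the $v_i$. If we replace them by one even generator $x$, then $G$ becomes zero. Thus the symmetrization of $G$ in these variables vanishes. If we replace them by $\gamma_ix$, with $x$ an odd generator and $\gamma_i$ odd generators of $\Lambda$, then $G$ again becomes zero. Substituting $x=\sum\delta_iv_i$, with further odd generators $\delta_i\in\Lambda$, we find that the alternation of $G$ in these variables vanishes as well.

Every Young diagram with $N$ boxes has a row or a column of length at least $m$. Hence the symmetrizer and the antisymmetrizer of $S_m$ generate $F[S_N]$ as a two-sided ideal, and so $G=0$. The variables $t,v_i,Y_i$ can be replaced by arbitrary elements of $\mathcal F(\Lambda)$. Therefore $W(x_1,\dots,x_j)$ is small. □

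## 4. TANGENT FUNCTIONALS

In this section, $J$ is a unital Jordan superalgebra over an algebraically closed field $K$.

**Definition.** A nonzero homogeneous functional $\psi$ on $J$ is *tangent* if there is an even functional $\tau$ such that $\tau(1)=1$ and
$$\psi(xy)=\tau(x)\psi(y)+\tau(y)\psi(x).\tag{7}$$

**LEMMA 4.** *If $\psi$ is tangent, then $\psi(S(J)^2)=0$. If moreover $\psi$ is odd, then $\psi(S(J))=0$.*

**Proof.** First let $\psi$ be even. Expanding $\psi((x^2y)x)=\psi(x^2(yx))$ by (7), we obtain
$$\psi(x)\bigl(\tau(x^2y)-2\tau(x)\tau(xy)+(2\tau(x)^2-\tau(x^2))\tau(y)\bigr)=0.$$
A nonzero even linear form is not a zero divisor among polynomial functions, so the second factor vanishes. Its linearization shows that $\tau((xx')y)$ is symmetric in $x,x',y$. Hence the radical $N$ of the form $\tau(xy)$ is an ideal, and
$$x^2\equiv2\tau(x)x+(\tau(x^2)-2\tau(x)^2)1\pmod N.$$
Thus $J/N$ is the superalgebra of a superform, and is special. Consequently $S(J)\subseteq N\subseteq\ker\tau$, and (7) gives $\psi(S(J)^2)=0$.

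Now let $\psi$ be odd. By (E), it suffices to find a homomorphism from $J$ to a Kantor double through which $\psi$ factors.

(a) Let $\mathfrak g=\mathfrak{so}_3$ have basis $h_i$ with $[h_i,h_j]=\sum_k\varepsilon_{ijk}h_k$. We use the Tits–Allison–Gao Lie superalgebra [22]
$$L=(\mathfrak g\otimes J)\oplus\mathcal D,\qquad \mathcal D=(J\wedge J)/\langle xy\wedge z+yz\wedge x+zx\wedge y\rangle.$$
Here
$$[h_i\otimes x,h_j\otimes y]=[h_i,h_j]\otimes xy+\delta_{ij}\,x\wedge y,$$
and $x\wedge y$ acts through the derivation $z\mapsto y(xz)-x(yz)$. The subalgebra $\mathfrak g\otimes1$ acts trivially on $\mathcal D$. Define an even $\mathfrak g$-invariant functional on $L$ by
$$\phi(\mathfrak g\otimes J)=0,\qquad\phi(x\wedge y)=\psi(x)\psi(y).$$
It is well defined by (7), because the values of $\psi$ anticommute.

Choose an odd $w\in J$ with $\psi(w)=1$, and put $\vartheta_i=h_i\otimes w$. Then $[\vartheta_i,\vartheta_j]=\delta_{ij}c$, where $\phi(c)\ne0$, and $[c,\vartheta_i]=0$ by the Jacobi identity.

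Adjoin $s=c^{-1/2}$ to the Lie–Poisson superalgebra $\operatorname{Sym}(L)$. The bracket extends to the resulting algebra $\mathcal S$, and $\phi$ extends to an algebra homomorphism $\mathcal S\to K$. The elements $\theta_i=s\vartheta_i$ satisfy $\{\theta_i,\theta_j\}=\delta_{ij}$. Thus the maps $\{\theta_i,\cdot\}$ are anticommuting odd derivations dual to the $\theta_j$. It follows that
$$\mathcal S=P'\otimes\textstyle\bigwedge(\theta_1,\theta_2,\theta_3)$$
as Poisson superalgebras, where $P'$ is the Poisson centralizer of the $\theta_i$.

(b) The algebra $\mathfrak g$ acts locally finitely on $P'$. Let $P'_+$ be the sum of its nontrivial isotypic components. We claim that
$$\phi\{g_1,\{g_2,\dots,\{g_r,f\}\dots\}\}=0\qquad(f\in P'_+,\ g_i\in P',\ r\ge0).\tag{8}$$
For $r=0$, this follows from the invariance of $\phi$.

For $r=1$, let $df\in L$ be the differential of $f$ at the point $\phi$, so that $\phi\{f,g\}=\phi[df,dg]$. Equivariance gives $df\in\mathfrak g\otimes J$. The equalities $\{f,\theta_i\}=0$ give $\phi[df,\vartheta_i]=0$, whence $df\in\mathfrak g\otimes\ker\psi$. This subspace is orthogonal to $L$ for the form $\phi[\cdot,\cdot]$.

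Suppose (8) holds for $r-1$. Then its left side is supersymmetric in the $g_i$. By the case $r=1$, it vanishes if $g_1\in P'_+$, and hence if any $g_i\in P'_+$. If all $g_i$ are invariant, then the iterated bracket belongs to $P'_+$. This proves (8).

(c) Let $P$ be the quotient of $P'$ by the Poisson ideal generated by $P'_+$. Then $\mathfrak g$ acts trivially on $P$, and by (8), $\phi$ factors through $P\otimes\bigwedge(\theta_1,\theta_2,\theta_3)$.

The adjoint module occurs twice in the exterior algebra. Hence $h_k\otimes x$ is mapped to
$$-\alpha(x)\theta_i\theta_j+\beta(x)\theta_k$$
for cyclic $(i,j,k)$, where $\alpha,\beta\colon J\to P$ are linear. The relation $[h_1\otimes x,h_2\otimes y]=h_3\otimes xy$ becomes
$$\alpha(xy)=\alpha(x)\alpha(y)+\{\beta(x),\beta(y)\},\qquad\beta(xy)=\alpha(x)\beta(y)+\alpha(y)\beta(x).$$
So $(\alpha,\beta)$ is a homomorphism to the double (1). Applying $\phi$ to $\{\theta_k,h_k\otimes x\}$ shows that $\phi\circ\beta$ is a nonzero multiple of $\psi$. □

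**Remark.** The superalgebra $D_t$ has basis $e_1,e_2,x,y$, where the $e_i$ are orthogonal idempotents acting on the odd part as $1/2$. The coefficient of $x$ is an odd tangent functional. Hence the simple superalgebras $D_t$ are i-special.

## 5. FUNCTIONALS OF FINITE RANK

Throughout this section, $J$ is a unital Jordan PI-superalgebra over an algebraically closed field $K$, and $I$ is an ideal satisfying two conditions.

(i) The ideal $I$ is generated by even elements $e_1,e_2,\dots$ with $e_j=e_{j+1}^3$.

(ii) There are a homomorphism $\pi$ from $J_0$ to a Jordan algebra $\bar J$ and an element $e\in I_0$ such that $\bar e=\pi(e)$ is a nonzero idempotent with $U_{\bar e}\bar J=K\bar e$.

Since $I^3$ is an ideal, (i) implies $I=I^3=I^2$. Define an even functional $\varphi$ by $U_{\bar e}\pi(a)=\varphi(a)\bar e$ for $a\in J_0$. Then $\varphi(I)\ne0$.

For a functional $\psi$ on $I$ or $J$, and for $u\in J$, put $(\psi\cdot u)(v)=\psi(vu)$. Let $\Phi$ be the space of those $\psi\in I^*$ for which $\psi\cdot J$ is finite-dimensional. Equivalently, the form $\psi(bc)$ on $J\times I$ has finite rank. Let $\mathcal B$ be the space of bilinear forms on $J\times I$ modulo forms of finite rank. Square brackets denote the class in $\mathcal B$ of a form in the variables $b\in J$, $c\in I$.

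**LEMMA 5.** *We have $\Phi\ne0$.*

**Proof.** Suppose that $\Phi=0$.

(a) The space $\varphi|_I\cdot J$ is infinite-dimensional. The form $B_y(b,c)=\varphi((bc)y)$ has finite rank only if $\varphi|_I\cdot y=0$. Hence the map $y\mapsto[B_y]$ has infinite rank. This remains true after restricting $b,c,y$ to suitable parities, whose sum is necessarily even. We fix these parities.

For any $m$, choose $y_1,\dots,y_m$ whose forms are independent modulo forms of finite rank. Then there are $b_\alpha,c_\alpha$ such that
$$\varphi((b_\alpha c_\beta)y_\gamma)=\delta_{\alpha\beta}\delta_{\alpha\gamma},\qquad 1\le\alpha,\beta,\gamma\le m.\tag{9}$$
Indeed, suppose the first $\alpha-1$ pairs have been chosen. Restrict the forms to the subspaces of finite codimension orthogonal to these pairs. By (G), there is $b_\alpha$ for which the $m$ restricted functionals $B_{y_\gamma}(b_\alpha,\cdot)$ are independent. We then choose $c_\alpha$ accordingly.

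(b) Let $\mathcal V$ be a PI-variety over $K$ containing $J$. Take variables $X_i,Z_i,Y_i$ $(1\le i\le k)$ and $E$. Put $n=3k+1$ and
$$u_{ijl}=U_E((X_iZ_j)Y_l).$$
For a polynomial $P$ without constant term in $k^3$ commuting variables, define $\tilde P$ by replacing each monomial with a left-normed product of the corresponding $u_{ijl}$.

Apart from the algebras $J(V)$, the variety $\mathcal V$ contains only finitely many finite-dimensional simple $K$-algebras, because its defining identity fails in symmetric matrices of large order. A polynomial in $n$ variables vanishes on every $J(V)$ if it vanishes on the nondegenerate one with $\dim V=2n$.

For large $k$, all algebras of the resulting finite list have dimension at most $2n+1$. Evaluation at generic elements shows that, modulo their common identities, the Jordan polynomials of degree at most $5D$ in $n$ variables span a space of dimension $O(D^{n(2n+1)})$. On the other hand, the polynomials $P$ of degree at most $D$ form a space whose dimension grows like $D^{k^3}$.

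Choose $k$ with $k^3>n(2n+1)$. Then there is $P\ne0$ such that $\tilde P$ vanishes on the whole list. By (A), $\tilde P$ lies in the McCrimmon radical of the free algebra of $\mathcal V$. Hence $\tilde P^N=0$ is an identity of $\mathcal V$ for some $N$.

(c) Take $m=k^3\deg P^N$ in (9). Label the indices $\alpha$ by triples $(i,j,l)$, using each label $\deg P^N$ times. In $J(\Lambda)$, substitute $E=e$ and
$$X_i=\sum\xi_\alpha b_\alpha,\qquad Z_j=\sum\zeta_\alpha c_\alpha,\qquad Y_l=\sum\eta_\alpha y_\alpha.$$
The sums run over the indices whose first, second, or third label is $i$, $j$, or $l$, respectively. The coefficients are distinct generators of $\Lambda$ of the required parities. Then $u_{ijl}\in\Lambda_0\otimes J_0$, and by (9),
$$\pi(u_{ijl})=s_{ijl}\,\bar e,\qquad s_{ijl}=\pm\sum_{\alpha\text{ labeled }(i,j,l)}\xi_\alpha\zeta_\alpha\eta_\alpha.$$
Thus $P^N(s_{ijl})=0$. But the elements $\xi_\alpha\zeta_\alpha\eta_\alpha$ are even, and their square-free products are linearly independent. Each sum has $\deg P^N$ terms, so $P^N(s_{ijl})\ne0$, a contradiction. □

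**LEMMA 6.** *At least one of the following statements holds:*

(1) *$J$ has a tangent functional that does not vanish on $I$;*

(2) *there is a homomorphism from $J$ to a linearly compact Jordan superalgebra which has dense image and does not vanish on $I$.*

**Proof.** For $\lambda\in\mathcal B^*$, define $Z_\lambda\colon I^*\to J^*$ by
$$(Z_\lambda\psi)(a)=\lambda[\psi((bc)a)].$$
Let $Z'_\lambda\psi$ be the restriction of $Z_\lambda\psi$ to $I$.

Let $\psi\in\Phi$. If one factor of a product depends only on $b$, and the other lies in $I$ and depends only on $c$, then $\psi$ of that product has finite rank. Hence (3) gives
$$[\psi(((bc)a)u)]=[\psi((bc)(au))],\qquad a,u\in J.$$
This has the following consequences:
$$Z_\lambda(\psi\cdot u)=(Z_\lambda\psi)\cdot u,\qquad (Z'_\lambda\psi)\cdot u=\lambda[\psi\cdot((bc)u)]\in\psi\cdot J.\tag{10}$$
In the second formula, $\lambda$ is applied to a form with values in the finite-dimensional space $\psi\cdot J$. Using that formula with $u=1$, and then the first formula, we obtain
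$$Z_\mu Z'_\lambda\psi=\lambda[Z_\mu(\psi\cdot(bc))]=\lambda[(Z_\mu\psi)\cdot(bc)]=Z_\lambda Z'_\mu\psi,\tag{11}$$
with the usual sign for odd $\lambda,\mu$.

Choose a nonzero homogeneous $\psi_0\in\Phi$ by Lemma 5. The space $\{\psi\in I^*\mid\psi\cdot J\subseteq\psi_0\cdot J\}$ is nonzero, finite-dimensional, and contained in $\Phi$. By (10) and (11), the $Z'_\lambda$ preserve it and supercommute on it. They therefore have a common homogeneous eigenvector:
$$Z'_\lambda\psi=\chi(\lambda)\psi,$$
where $\chi$ vanishes on odd $\lambda$.

*Case $\chi\ne0$.* Fix an even $\lambda$ with $\chi(\lambda)=1$, and put $\tilde\psi=Z_\lambda\psi$. This functional extends $\psi$, and (11) gives $Z_\mu\psi=\chi(\mu)\tilde\psi$ for all $\mu$. By (3),
$$[\psi((bc)(aa'))]=[\psi(((ba)c)a')]+[\psi(((ba')c)a)].$$
Define $\lambda_a\in\mathcal B^*$ by $\lambda_a[B(b,c)]=\lambda[B(ba,c)]$, and put $\tau(a)=\chi(\lambda_a)$. Applying $\lambda$ to the last equality yields (7) for $\tilde\psi$ and $\tau$. Also $\tau$ is even and $\tau(1)=1$. Thus (1) holds.

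*Case $\chi=0$.* Put
$$C=\{\psi'\in\Phi\mid Z_\lambda\psi'=0\text{ for all }\lambda\}.$$
A functional $\psi'\cdot u$ belongs to $\Phi$ exactly when $(Z_\lambda\psi')(u)=0$ for all $\lambda$. Together with (10), this gives $C\cdot J\subseteq C$ and $\psi\cdot I\subseteq C$. Since $I=I^2$, we have $C\ne0$.

Let $\mathcal A\subseteq J^*$ be spanned by the functionals $a\mapsto\psi'(au)$, with $\psi'\in C$ and $u\in I$. Their restrictions to $I$ lie in $C$, and are not all zero. For $\psi'\in C$, there is a finite decomposition
$$\psi'(av)=\sum f_i(a)\psi_i(v)\quad(a\in J,\ v\in I),\qquad f_i\in\mathcal A,\ \psi_i\in C.\tag{12}$$
For $u,v\in I$, identity (3) gives
$$(aa')(uv)=((au)a')v+((av)a')u+((uv)a')a-(au)(a'v)-(av)(a'u).$$
Apply $\psi'\in C$. By (12), used for $\psi'$, $\psi'\cdot u$, and $\psi'\cdot v$, each term on the right belongs to $\mathcal A\otimes\mathcal A$ as a form in $a,a'$.

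Since $I=I^2$, this shows that $\mathcal A$ is a coalgebra. Its dual is a linearly compact superalgebra, and $J\to\mathcal A^*$ is a homomorphism with dense image. The Jordan identity holds in $\mathcal A^*$ by continuity. Thus (2) holds. □

## 6. EXCEPTIONAL QUOTIENTS

**PROPOSITION 2.** *Let $J$ and $I$ be as in Sec. 5, and suppose that $I\subseteq S(J)$. Then there is a homomorphism of $J$ onto $\mathbb A$ or $K_{10}$, taken over $K$, that does not vanish on $I$.*

**Proof.** Since $I=I^2$, Lemma 4 excludes the first alternative of Lemma 6. Let $J\to\hat J$ be a homomorphism given by the second.

(a) By (F), some $e_j$ is nonzero in a finite-dimensional quotient of $\hat J_0$. Since $e_j=e_{j+k}^{3^k}$ for all $k$, some $e_i$ is not nilpotent there. Hence $\hat J_0$ has an open maximal ideal $\mathfrak m$ not containing the image of $I_0$.

Let $B$ be the quotient of $\hat J$ by the largest ideal whose even part lies in $\mathfrak m$. That ideal is closed. We keep the notation $\mathfrak m$ for its image in $B_0$. The image of $I$ in $B$ is nonzero, so $S(B)\ne0$. Moreover,
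$$H_0\not\subseteq\mathfrak m\quad\text{for every nonzero ideal }H\text{ of }B.\tag{13}$$

By (F), $B_0$ maps onto the product of its finite-dimensional simple discrete quotients, and idempotents lift. Choose an idempotent $\varepsilon$ congruent to $1$ modulo $\mathfrak m$ and lying in every other open maximal ideal. Let $B^1,B^{1/2},B^0$ be its Peirce spaces. The closed ideal $E$ generated by $\varepsilon$ is the closure of $B^1+B^{1/2}+B^{1/2}B^{1/2}$.

Suppose that $H$ is a closed ideal of $B$ or of $E$, and that $H_0\not\subseteq\mathfrak m$. Choose $h\in H_0$ congruent to $1$ modulo $\mathfrak m$. In every finite-dimensional discrete quotient of $B_0$, the element $U_\varepsilon h$ is the sum of $\varepsilon$ and a nilpotent element of the Peirce 1-space. Thus $\varepsilon$ lies in the closed subalgebra generated by $U_\varepsilon h$, and $E\subseteq H$. In particular, by (13), every nonzero closed ideal of $B$ contains $E$.

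(b) We show that $E$ has no nontrivial closed ideals. It remains to consider an ideal $H$ of $E$ contained in $\mathfrak m+B_1$. Let $H'$ be the largest subspace of $E\cap(\mathfrak m+B_1)$ stable under all maps
$$x\mapsto\{x,u,v\},\qquad x\mapsto\{u,x,v\}\qquad(u,v\in E).$$
Then $H\subseteq H'$.

If $a\in B^0$ is homogeneous, then $aB\subseteq B^0+B^{1/2}\subseteq\mathfrak m+B_1$. By (4), $H'+aH'$ is stable under the same maps. Hence $aH'\subseteq H'$. For $u\in B^1+B^{1/2}$, the equality
$$2(u\varepsilon)x=\{x,\varepsilon,u\}+\{x,u,\varepsilon\}$$
shows that $H'$ is also stable under multiplication by $B^1+B^{1/2}$. Thus $H'$ is an ideal of $B$, and (13) gives $H=H'=0$.

(c) We can now apply (D) to $E$. If $E$ is unital, then it is a direct summand of $B$, so $E=B$ by (a). Since $S(B)\ne0$, result (E) and the remark in Sec. 4 leave only $\mathbb A$ and $K_{10}$. The dense image of $J$ is then all of $B$.

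Suppose that $E=K_3$ or $JS$. Then $\varepsilon$ is the unit of $E_0$, so $B^1=E_0$ and $B^{1/2}=E_1$. Odd elements of $B^0$ annihilate $B^{1/2}$ by parity. Let $a\in B^0$ be even. By the Peirce relations, $R_a$ on $E_1$ commutes with multiplication by $E_0$, and $(ax)y=x(ay)$ for $x,y\in E_1$.

For $K_3$, the latter equality makes $R_a$ scalar on $E_1$. For $JS$, commutation makes it multiplication by a power series. In either case, $E_1$ has a closed hyperplane stable under $B^1+B^0$: any line in the first case, and $tE_1$ in the second.

Let $\psi$ be a nonzero functional vanishing on this hyperplane and on $B^1+B^0$. It is continuous, odd, and tangent. Here $\tau$ is zero on $E_1$, and on $B^1+B^0$ it is the scalar of the action on the one-dimensional quotient. By Lemma 4, $\psi$ vanishes on the closure of $S(B)$. That closure contains $E$ by (a), a contradiction. □

**THEOREM 2.** *Let $\mathcal V$ be a PI-variety, and let $q$ be a multilinear s-identity that holds in those of $\mathbb A$, $K_{10}$ which belong to $\mathcal V$. Then every even element of $T(q)(J)$ is nilpotent, for every superalgebra $J$ of $\mathcal V$.*

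**Proof.** Put $Q=T(q)$, and suppose that $Q(J)_0$ contains a non-nilpotent element. By (A), it has nonzero image in a quotient of $J_0$ which is a central order in a simple algebra. Extend scalars to an algebraic closure $K$ of the center of that simple algebra.

We obtain a homomorphism $\pi$ of $J_0$ onto a split simple algebra $\bar J$, with $\pi(Q(J)_0)=\bar J$. Choose $e\in Q(J)_0$ mapping to an idempotent $\bar e\ne0$ with $U_{\bar e}\bar J=K\bar e$.

Now replace $K,J,\bar J,\pi$ by their ultrapowers with respect to a nonprincipal ultrafilter on $\mathbb N$. The identities of $J$ are preserved. Let $e_j$ be the class of the sequence $(e^{3^{n-j}})_{n\ge j}$. Then $e_j=e_{j+1}^3$ and $\pi(e_j)=\bar e$. Each $e_j$ is a multiple of $e$, so it lies in $Q(J)$.

The ideal $I$ generated by the $e_j$ satisfies (i) and (ii). By Proposition 2, $J$ maps onto $\mathbb A$ or $K_{10}$, and $Q$ does not vanish on the image. This image belongs to $\mathcal V$, contrary to the choice of $q$. □

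## 7. MAIN RESULTS

**THEOREM 3.** *Let $\mathcal V$ be any variety of Jordan algebras. Let $q$ be a multilinear s-identity that holds in those of $\mathbb A$, $K_{10}$ which belong to $\mathcal V$. Then $T(q)$ is solvable modulo the identities of $\mathcal V$.*

*In particular, $S\cap\mathrm{Id}(\mathbb A)\cap\mathrm{Id}(K_{10})$ is the sum of all solvable T-ideals of $J[X]$.*

**Proof.** Choose $f\notin S$ with $T(q)T(f)=0$ by Proposition 1. Apply Theorems 2 and 1 to the subvariety of $\mathcal V$ defined by $f$. They show that, modulo the identities of $\mathcal V$, some term of the derived series of $T(q)$ lies in $T(f)$. The next term is zero.

Taking for $\mathcal V$ the variety of all Jordan algebras gives one inclusion in the last statement. The other holds because $SJ[X]$, $\mathbb A$, and $K_{10}$ have no nonzero solvable ideals. □

For a possibly nonunital superalgebra $J$, we take its identities and the ideals $Q(J)$ to be those of its unital hull. The T-ideals used below vanish on $F$, so their values lie in $J$.

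A prime superalgebra has no nonzero solvable ideal. Indeed, passing repeatedly from an ideal to its cube would produce a nonzero ideal $I$ with $\{I,I,I\}=0$.

**THEOREM 4.** *A prime Jordan superalgebra $J$ is i-special or has the same identities as $\mathbb A$ or $K_{10}$. If $J$ is simple and not i-special, then it is unital, and it is a form of $\mathbb A$ or $K_{10}$ over its center.*

**Proof.** Let $\mathcal V$ be the variety defined by the identities of $J$. Let $Q$ be the intersection of $S$ with the ideals $\mathrm{Id}(B)$, where $B$ runs over those of $\mathbb A$, $K_{10}$ which belong to $\mathcal V$. By Theorem 3, $Q(J)=0$.

For T-ideals $Q_1,Q_2$, we have
$$\{Q_1(J),Q_2(J),Q_1(J)\}\subseteq(Q_1\cap Q_2)(J).$$
By primeness, either $S(J)=0$ or $\mathrm{Id}(B)(J)=0$ for some $B\in\mathcal V$ as above. In the second case, $J$ and $B$ have the same identities.

Let $J$ be simple and not i-special. It is prime, so it has the same identities as $B=\mathbb A$ or $K_{10}$. The multiplication algebra of $B$ is $M_{27}(F)$ or $M_{6|4}(F)$. By Razmyslov's theorem [23], each of these has a multilinear polynomial whose values are scalar and not all zero.

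Substitute suitable products of multiplication operators into that polynomial, and apply the result to $1$. We obtain a multilinear Jordan polynomial which vanishes on $F$, and whose values on $B$ are scalar and not all zero. Its values on $J$ are therefore central and not all zero.

A nonzero odd central element would generate an ideal with zero square. Hence $J$ has a nonzero even central element, and simplicity implies that $J$ is unital. Its center $k$ is a field, and all scalar extensions $J\otimes_kK$ are simple.

As in the proof of Theorem 2, some algebraically closed $K$ provides the data (ii) for $I=J\otimes_kK$. Condition (i) holds with $e_j=1$. Proposition 2 now gives an isomorphism of $J\otimes_kK$ with $\mathbb A$ or $K_{10}$ over $K$. □

**THEOREM 5.** *Every prime Jordan algebra over a field of characteristic 0 is i-special or is an Albert ring.*

**Proof.** By Theorem 4, we need only consider a prime algebra $J$ satisfying the identities of $K_{10}$ or of $\mathbb A$.

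Suppose that $J$ satisfies the identities of $K_{10}$. The free algebra of this variety is generated by generic elements $x_i\in K_{10}(\Lambda)$, each having four odd coordinates. The even part of $K_{10}$ is special. Hence the coordinates of any s-identity $s(x_1,\dots,x_r)$ lie in the ideal of $\Lambda$ generated by $4r$ odd elements, which is nilpotent.

Thus $s(x_1,\dots,x_r)$ generates a nilpotent ideal in the free algebra. Every value of $s$ in $J$ therefore generates a nilpotent ideal, and so is zero. Hence $J$ is i-special.

Suppose that $J$ satisfies the identities of $\mathbb A$. We show that $J$ is nondegenerate. Let $U_zJ=0$. For every $t$ in the unital hull,
$$(U_tz)^3=U_tU_zU_tU_tz=0.$$
Consider the algebra in the variety of $\mathbb A$ with generators $z,y_1,y_2,\dots$ and relations $(U_tz)^3=0$ for all $t$. It is graded by the degree in $z$, and is a polynomial module for the general linear group acting on the $y_i$.

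Polynomials alternating in 28 variables vanish on $\mathbb A$. Hence each irreducible submodule has a highest weight vector involving only $z,y_1,\dots,y_{27}$. By Lemma 2 with $r=27$, all components of sufficiently large degree in $z$ vanish. Thus $z$ generates a nilpotent ideal of $J$, and $z=0$.

Now (A) shows that $J$ is special or is an Albert ring. □

**COROLLARY.** *The intersection of all prime ideals of $J[X]$ is $S\cap\mathrm{Id}(\mathbb A)$, and it coincides with the McCrimmon radical.*

**Proof.** By Theorem 5, every prime ideal contains $S$ or $\mathrm{Id}(\mathbb A)$. These two ideals themselves have prime nondegenerate quotients, namely $SJ[X]$ and the algebra of generic elements of $\mathbb A$. It remains to apply (A). □
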